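\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem*{thm}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{conj}{Conjecture}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calT}{{\mathcal T}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\title{Families of quadratic rational functions with a periodic point of period greater than $12$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle
\begin{abstract}
We prove that a non-isotrivial quadratic rational function over a complex function field of genus $0$ or $1$ has no rational periodic point of period greater than $12$. More precisely, for every $n\geq 13$, a curve of genus $g$ on the moduli surface of quadratic rational functions with a marked point of period $n$ has degree at most $40(g-1)$ with respect to the lines of the moduli plane $M_2$. Consequently, for such $n$, no curve on this surface has infinitely many points over a number field.
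\end{abstract}

\section{Introduction}

This article concerns the periods that can occur in algebraic families of quadratic rational functions. We give a small absolute bound for these periods when the base of the family is a rational or an elliptic curve.

Let $\phi:\PP^1\to\PP^1$ be a rational function over a field $K$. We say that $x\in\PP^1(K)$ has \emph{period} $n$ if $n$ is the least positive integer with $\phi^n(x)=x$, and that $x$ is \emph{preperiodic} if its forward orbit is finite. Morton and Silverman \cite{MS} conjectured that over a number field $K$ the number of preperiodic points is bounded in terms of $[K:\Q]$ and $\deg\phi\geq2$. In degree $2$, computations suggest a precise bound on the period.

\begin{conj}[Benedetto, Chen, Hyde, Kovacheva and White \cite{BCHKW}]
A $\Q$-rational periodic point of a quadratic rational function over $\Q$ has period at most $7$.
\end{conj}

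Quadratic rational functions with a marked point of period $n$ are parametrized, up to conjugation, by a surface $M_2(n)$. For small $n$ these surfaces have many rational points.

\begin{thm}[Blanc, Canci and Elkies \cite{BCE}]
The surface $M_2(n)$ is rational for $n\leq5$. The surface $M_2(6)$ is of general type, and it contains rational and elliptic curves that supply infinitely many $\Q$-rational points.
\end{thm}

This raises the geometric question behind the conjecture: how large can $n$ be if $M_2(n)$ contains a curve of genus $0$ or $1$? For elliptic curves, the corresponding question is answered by the genus formula for $X_1(n)$. Here one has to control all curves on infinitely many surfaces.

To state the question over function fields, let $B$ be a smooth projective complex curve of genus $g$, let $K=\C(B)$, and let $\phi\in K(z)$ be quadratic. By Milnor \cite{Mil93}, the first two elementary symmetric functions $\sigma_1,\sigma_2$ of the fixed point multipliers identify the moduli space $M_2$ with the affine plane. The \emph{height} of $\phi$ is
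\[
h(\phi)=\sum_{p\in B}\max\{0,-\ord_p\sigma_1,-\ord_p\sigma_2\},
\]
the degree of the pullback of a line under $(1:\sigma_1:\sigma_2):B\to\PP^2$. We call $\phi$ \emph{isotrivial} if $h(\phi)=0$.

Doyle and Poonen \cite{DP} proved uniform boundedness over function fields for the polynomials $z^d+c$. Looper \cite{Loo} treated all polynomials, assuming a generalization of the $abc$ conjecture. For rational functions, the closest result is the following, which we quote in degree $2$.

\begin{thm}[Ji and Xie \cite{JX}]
Fix an irreducible curve $Y\subset M_2$. If $\phi$ is non-isotrivial and its image in $M_2$ lies in $Y$, then the number of $K$-rational preperiodic points of $\phi$ is bounded in terms of $Y$ and the gonality of $B$.
\end{thm}

Since this bound depends on $Y$, it does not exclude rational curves from any given surface $M_2(n)$. Our main result does so for all $n\geq13$.

\begin{theorem}\label{thm:main}
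Let $B$ have genus $g$, and let $\phi$ be a non-isotrivial quadratic rational function over $\C(B)$ with a $\C(B)$-rational point of period $n\geq13$. Then $g\geq2$ and
\[
h(\phi)\leq40(g-1).
\]
\end{theorem}

\begin{corollary}\label{cor}
Let $k$ be a number field and let $n\geq13$. Every curve on $M_2(n)$ has only finitely many $k$-rational points. In particular, on any curve in $M_2$, only finitely many conjugacy classes contain a function over $k$ with a $k$-rational point of period $n$.
\end{corollary}

Together with \cite{BCE}, Theorem \ref{thm:main} shows that the largest period over a base of genus at most $1$ lies between $6$ and $12$. We do not decide whether the periods $7,\dots,12$ occur, and we say nothing about isolated $k$-rational points of $M_2(n)$.

The proof rests on the fact that a point of the cycle which meets a critical value in a good fiber is tangent to it. The product formula forces many such tangencies, while the Milnor--Wood inequality limits their number (Proposition \ref{prop:mw}). In Section \ref{sec:suff} we combine these facts and reduce Theorem \ref{thm:main} to one inequality at each place of $K$. In Section \ref{sec:local} we verify that inequality for the five types of places in Table \ref{table:types}. As in the work of Benedetto \cite{Ben} and Baker \cite{Bak}, the local estimates come from averaging over pairs of points.

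\begin{table}[ht]
\centering
\caption{The five types of places. The integer $r$ and the segment $J$ are defined in Section \ref{sec:semi}, and the local term $R_p$ in Section \ref{sec:suff}.}\label{table:types}
\medskip
\begin{tabular}{|c|c|l|c|}\hline
ID & Reduction & Position of the cycle & Lower bound for $R_p$\\ \hline\hline
G1 & $r=0$ & all points in distinct directions & $0$\\ \hline
G2 & $r=0$ & two points in the same direction & $0$\\ \hline
B1 & $r\geq1$ & no point in the direction of $J$ & $1.06\,r-1$\\ \hline
B2 & $r\geq2$ & some point in the direction of $J$ & $0.585\,r-1$\\ \hline
B3 & $r=1$ & some point in the direction of $J$ & $0.05$\\ \hline
\end{tabular}
\end{table}

\section{Preliminaries}

\subsection{The tree at a place}\label{sec:tree}
For each $p\in B$ we fix an extension of $\ord_p$ to $\bar K$, and we omit $p$ from the notation when possible. Let $\calH$ be the Berkovich hyperbolic tree at $p$ (see \cite{BR}). Its metric is normalized so that the discs $\{\ord(z-a)\geq s\}$ and $\{\ord(z-a)\geq s'\}$ are at distance $|s-s'|$. The points of $\PP^1(\bar K)$ are ends of $\calH$.

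The lines joining points of $\PP^1(K)$ form a simplicial subtree $\calT$. Its edges have length $1$, and its vertices are the discs with $a\in K$ and $s$ an integer. The group $\mathrm{PGL}_2(K)$ acts on $\calT$ by automorphisms.

Let $\xi\in\calH$ be the unit disc in the coordinate given by a matrix $M\in\mathrm{SL}_2(\bar K)$. A \emph{direction} is a component of $\calH\setminus\{\xi\}$, that is, a residue class in this coordinate. We say that $x$ lies \emph{beyond} $\eta$ if $\eta$ is on the path $[\xi,x)$. We write $(x|y)$ for the length of $[\xi,x)\cap[\xi,y)$, so that
\[
(x|y)\geq\min\{(x|z),(z|y)\}.
\]
Represent points of $\PP^1(\bar K)$ by vectors, and let $\nu(x)$ be the least order of the two coordinates of $Mx$. Then
\begin{equation}\label{eq:gromov}
(x|y)=\ord(x\wedge y)-\nu(x)-\nu(y).
\end{equation}

Let $c_1,c_2$ be the critical points of $\phi$, and let $v_j=\phi(c_j)$. Let $A\subset\calH$ be the line joining $c_1,c_2$, and let $V$ be the line joining $v_1,v_2$. Let $\iota\in\mathrm{PGL}_2(K)$ be the involution with $\phi\circ\iota=\phi$. In suitable coordinates on the source and the target, $\phi$ is $z\mapsto z^2$. Since the residue characteristic is $0$, we obtain the following description.
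\begin{itemize}
\item The fibers of $\phi$ on $\calH$ are the orbits of $\iota$, and the fixed locus of $\iota$ is $A$.
\item The map $\phi$ sends $A$ onto $V$ and doubles lengths on $A$.
\item Each component of $\calH\setminus A$ is mapped isometrically onto a component of $\calH\setminus V$.
\end{itemize}

\subsection{Semistable reduction}\label{sec:semi}
Let $F$ be a pair of quadratic forms over $K$ that represents $\phi$. Let $f_p$ be the least order of a coefficient of $MFM^{-1}$, and let $F_p$ be $MFM^{-1}$ divided by an element of order $f_p$. Write the reduction of $F_p$ as $H\cdot G$, where $H$ is the greatest common divisor of its two coordinates.

We use the following form of semistable reduction. It is part of Silverman's identification of the semistable compactification of $M_2$ with $\PP^2$ \cite{Sil}; see also \cite{DeM}.

\begin{thm}
One can choose $M$ so that $H$ has no multiple root and no root of $H$ is fixed by the (possibly constant) map $G$. For such a choice,
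\[
r=r_p:=\ord_p\Res(F_p)=\max\{0,-\ord_p\sigma_1,-\ord_p\sigma_2\}.
\]
\end{thm}

We make such a choice at every $p$, with $M=1$ for all but finitely many $p$. Thus $r_p$ is an integer and $\sum_pr_p=h(\phi)$. Put
\[
u(x)=\nu(F(x))-2\nu(x)-f_p.
\]
Write $\phi^{-1}(\xi)=\{\xi',\xi''\}$. Let $I=[\xi',\xi'']$, let $\mu$ be the midpoint of $I$, and let $J=[\xi,\phi(\mu)]$. The next lemma contains what we need of the local dynamics, which is described in much greater detail by Kiwi \cite{Kiwi}.

\begin{lemma}\label{lem:tree}
\begin{enumerate}
\item The segment $I$ contains $\xi$ and has length $r$, and $u(x)$ is the length of $I\cap[\xi,x)$.
\item Each half of $I$ is mapped isometrically onto $J$, and
\[
I\cap A=\{\mu\},\qquad J\cap V=\{\phi(\mu)\},\qquad I\cap J=\{\xi\}.
\]
In particular $(v_1|v_2)=r/2$.
\item The length of $J\cap[\xi,\phi(x))$ is the distance from the projection of $x$ on $I$ to the nearer endpoint of $I$.
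\item If $r>0$ and a point of period greater than $1$ lies in the direction of $J$, then $\xi$ is an endpoint of $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in the coordinate given by $M$, with vectors normalized by $\nu=0$. For general $w\in\PP^1(\C)$, the form $F_p(x)\wedge w$ is a unit times $(x\wedge y')(x\wedge y'')$, where $y',y''$ are the preimages of $w$. The preimage of the ray $[\xi,w)$ consists of the rays $[\xi',y')$ and $[\xi'',y'')$, whose initial directions vary with $w$. Taking $w$ general with respect to $x$ gives
\[
u(x)=(x|\xi')+(x|\xi'').
\]
Computing the resultant from two general values of $w$ gives
\[
r=d(\xi,\xi')+d(\xi,\xi'')+2(\xi'|\xi'').
\]
We also see that the roots of $H$, with multiplicity, are the directions containing $\xi'$ and $\xi''$. As $H$ has no multiple root, $(\xi'|\xi'')=0$. This proves (1).

Since $\iota$ exchanges $\xi'$ and $\xi''$, everything in (2) except $I\cap J=\{\xi\}$ follows from Section \ref{sec:tree}. For this last assertion we may assume $r>0$. If $\xi$ is an endpoint of $I$, then $\phi(\xi)=\xi$, and $G$ is the action of $\phi$ on directions. It sends the root of $H$, which is the direction of $I$, to the direction of $J$. These directions are therefore different.

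If $\xi$ is interior to $I$, then $G$ is constant. Its value is the direction of $\phi(\xi)\in J$, which is again not a root of $H$. In this case $\phi$ maps the corresponding residue disc to itself by a power series with constant reduction. It strictly decreases distances there, so the disc contains no point of period greater than $1$. This proves (2) and (4).

Suppose that $x$ does not project to $\mu$. Then $x$ lies in the same component of $\calH\setminus A$ as the nearer endpoint of $I$, and (3) holds because $\phi$ is an isometry on that component. If $x$ projects to $\mu$, then $\phi(x)$ does not lie in a component of $\calH\setminus V$ containing $\xi$, so $[\xi,\phi(x))$ contains $J$.
\end{proof}

\subsection{An inequality of Milnor--Wood type}

\begin{prop}\label{prop:mw}
Let $C$ be a smooth projective complex curve of genus $\gamma$, and let $y_1,\dots,y_N\in\C(C)$ be distinct, with $N\geq3$. Let $S$ be the set of $P\in C$ at which the numbers $\ord_P(y_i-y_k)$, $i\neq k$, are not all equal. Then
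\[
-\sum_{P\in C}\min_{i\neq k}\ord_P(y_i-y_k)\leq\max\{2\gamma-2,0\}+\#S.
\]
\end{prop}

For $N=3$ this follows from the $abc$ theorem for function fields. In general it is a version, for degenerating families, of the inequality of Milnor \cite{Mil58} and Wood \cite{Wood}. That inequality was applied to surface bundles by Morita \cite{Mor} and to their sections by Baykur, Korkmaz and Monden \cite{BKM}. Compare also the topological proof of Szpiro's inequality in \cite{ABKP}, and Yamanoi's theorem on moving targets \cite{Yam}. The exact constants matter for us, so we give a proof in the appendix.

\section{Sufficiency of a local inequality}\label{sec:suff}

Let $x_i\in\PP^1(K)$, indexed modulo $n$, be a cycle of length $n\geq13$ with $\phi(x_i)=x_{i+1}$. Let $N$ be the least divisor of $n$ with $N\geq13$. A \emph{block} is a set
\[
X=\{x_{i+kn/N}:0\leq k<N\}.
\]
The blocks partition the cycle and are permuted by $\phi$. We write $\langle\,\cdot\,\rangle$ for the average over the blocks.

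For each prime $\ell$ dividing $N$ we define
\[
w_\ell=\max\Big\{0,\,1-\frac{6(\ell-1)}{N-1}\Big\},\qquad\text{and we put}\qquad W=\sum_{\ell\mid N}w_\ell,\qquad\lambda=6.4+W.
\]
These constants satisfy
\begin{equation}\label{eq:lambda}
\lambda\leq N/2,\qquad\lambda<7.62,\qquad\lambda\leq7\ \text{ if }N\leq17.
\end{equation}
Indeed, for $N=13,\dots,17$ the values of $W$ are $0,\frac7{13},\frac17,\frac35,0$. In general, let $\ell_0$ be the least prime factor of $N$. By minimality $N\leq12\ell_0$, so $N$ has at most two prime factors. If $\ell_0=2$ then $W\leq\frac{17}{23}+\frac{11}{23}$, and if $\ell_0\geq3$ then $W\leq\frac{23}{35}+\frac12$. In both cases $W<1.22$.

We now fix a place $p$. For a block $X$ and $j=1,2$, let $x,x'$ range over $X\setminus\{v_j\}$ and put
\[
t_j(X)=\max_x\,(x|v_j),\qquad
\beta_j(X)=\max_{x\neq x'}\big\{(x|v_j)+(x'|v_j)-(x|x')\big\}.
\]
We call $(X,v_j)$ \emph{degenerate} at $p$ if the numbers in the second maximum are not all equal. Let $L=K(c_1,c_2)=K(v_1,v_2)$. We put $s(X)=2$ if $p$ ramifies in $L$, and otherwise we let $s(X)$ be the number of $j$ for which $(X,v_j)$ is degenerate. Finally, put
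\[
U=\frac1n\sum_iu(x_i),\qquad
D_k=\frac1n\sum_i(x_i|x_{i+k}),\qquad
E=\frac1{2n}\sum_X\sum_{x\in X}\sum_{j=1}^2\min\{(x|v_j),t_j(X)\}.
\]
The minimum in $E$ matters only when $x=v_j$. Let $D$ be the mean of $D_k$ over the $N-1$ nonzero multiples $k$ of $n/N$ modulo $n$.

\begin{lemma}\label{lem:global}
For every $k\not\equiv0\pmod n$ and every block $X$,
\begin{align}
\sum_p(D_k-2U+r/2)&=0,\label{eq:G1}\\
\sum_p(E-U)&\geq0,\label{eq:G2}\\
\sum_p\big(\beta_1(X)+\beta_2(X)-s(X)-r\big)&\leq2\max\{2g-2,0\}.\label{eq:G3}
\end{align}
\end{lemma}

\begin{proof}
Write $h=h(\phi)$. Represent the $x_i$ by vectors over $K$, and $v_1,v_2$ by a Galois-stable pair of vectors. Put $\alpha(x)=-\sum_p\nu_p(x)$, and let $\bar\alpha$ be the mean of the $\alpha(x_i)$. By \eqref{eq:gromov} and the product formula, distinct $K$-rational points satisfy
\[
\sum_p(x|y)=\alpha(x)+\alpha(y).
\]
Since $r_p=\ord_p\Res(F)-4f_p$, we have $\sum_pf_p=-h/4$. Hence $\sum_pu(x_i)=2\alpha(x_i)-\alpha(x_{i+1})+h/4$, and so $\sum_pU=\bar\alpha+h/4$. This proves \eqref{eq:G1}.

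The product formula for $(v_1\wedge v_2)^2\in K$ and Lemma \ref{lem:tree}(2) give $\alpha(v_1)+\alpha(v_2)=h/2$. If neither $v_j$ is in the cycle, the product formula for $(x_i\wedge v_1)(x_i\wedge v_2)\in K$ then gives $\sum_pE=\bar\alpha+h/4$. Suppose instead that some $v_j$ lies in a block $X$, so that $L=K$. For fixed distinct $x,x'\in X\setminus\{v_j\}$ we have
\[
\sum_pt_j(X)\geq\sum_p\big((x|v_j)+(x'|v_j)-(x|x')\big)=2\alpha(v_j).
\]
The same computation now gives $\sum_pE\geq\bar\alpha+h/4$. This proves \eqref{eq:G2}.

For \eqref{eq:G3}, send $v_j$ to $\infty$ by a M\"obius transformation over $L$. We may arrange that the images $y_x$ of the points $x\in X\setminus\{v_j\}$ satisfy
\[
y_x-y_{x'}=\frac{x\wedge x'}{(x\wedge v_j)(x'\wedge v_j)}.
\]
By \eqref{eq:gromov}, $-\min\ord_p(y_x-y_{x'})=\beta_j(X)+2\nu_p(v_j)$. The sum of these numbers over $j$ and $p$ is $\sum_p(\beta_1(X)+\beta_2(X)-r)$.

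If $L=K$, we apply Proposition \ref{prop:mw} on $B$ for $j=1,2$ and add the results. If $L\neq K$, the two embeddings of $L$ exchange $v_1$ and $v_2$. The same sum is then the left side of Proposition \ref{prop:mw} for $v_1$ on the curve $C$ with function field $L$. By Riemann--Hurwitz, $\max\{2\gamma-2,0\}$ is at most $2\max\{2g-2,0\}$ plus the number of ramified places. A ramified place contributes $1$ to this number and at most $1$ to $\#S$. An unramified place contributes $s(X)$ to $\#S$.
\end{proof}

We combine the three statements of Lemma \ref{lem:global} into the local term
\[
R_p=\tfrac12\langle\beta_1+\beta_2-s-r\rangle-\lambda(E-U)+6\Big(D-2U+\frac r2\Big)+\sum_{\ell\mid N}w_\ell\Big(D_{n/\ell}-2U+\frac r2\Big).
\]

\begin{prop}\label{prop:local}
At every place $p$ we have $R_p\geq r_p/20$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor}, assuming Proposition \ref{prop:local}]
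By Lemma \ref{lem:global},
\[
0<\frac{h(\phi)}{20}\leq\sum_pR_p\leq\max\{2g-2,0\},
\]
which is the theorem.

For the corollary, identify $M_2(n)$ with the variety of quadratic functions for which $0\mapsto\infty\mapsto1$ is the beginning of an $n$-cycle. Its map to $M_2$ has finite fibers. An irreducible complex curve on $M_2(n)$ therefore gives a non-isotrivial function over its function field, with a rational point of period $n$. So the curve has geometric genus at least $2$, and Faltings' theorem \cite{Fal} applies.
\end{proof}

\section{Verifying the local inequality}\label{sec:local}

We establish the five bounds of Table \ref{table:types}. Each of them is at least $r/20$, so this proves Proposition \ref{prop:local}.

\subsection{Places of potentially good reduction}
Let $r=0$. Then $U=0$, the point $\xi$ lies on $A$ and is fixed by $\phi$, and
\begin{equation}\label{eq:tangent}
(\phi(x)|v_j)=2(x|c_j).
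\end{equation}
Let $m$ be the number of directions that contain points of the cycle. Then $m$ divides $n$, and $(x_i|x_k)>0$ if and only if $i\equiv k\pmod m$.

If $m\geq3$, then $\xi$ is a branch point of $\calT$, hence a vertex. The critical points have distinct reductions, so by Hensel's lemma they are defined over the completion of $K$. In this case $p$ is unramified in $L$, and the finite values of $(x_i|x_k)$ and $(x_i|c_j)$ are integers.

\subsubsection{G1}
Here $m=n$, so every $D_k$ vanishes. For each $j$, at most one point of the cycle lies in the direction of $v_j$. If there is no such point, or if that point is $v_j$ itself, then the index $j$ contributes $0$ to $R_p$.

Otherwise, let $x_i$ be that point and let $t=(x_i|v_j)$. By \eqref{eq:tangent}, $t\geq2$. The block of $x_i$ has $\beta_j=t$, while the other blocks have $\beta_j=0$ and are not degenerate. By \eqref{eq:lambda}, the contribution of $j$ to $R_p$ is
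\[
\frac{N(t-1)-\lambda t}{2n}\geq0.
\]

\subsubsection{G2}
Here $m<n$. For distinct $x,y$ in the same direction we have $(\phi(x)|\phi(y))\geq(x|y)$, with strict inequality if that direction contains a critical point. Following the pair $x_i,x_{i+m}$ once around the cycle, we see that no $x_i$ lies in the direction of a critical point.

Hence every $(x_i|v_j)$ vanishes, $E=0$, and $\beta_j(X)=-\delta(X)$, where $\delta(X)$ is the least value of $(x|x')$ on $X$. Therefore
\[
R_p=6D+\sum_\ell w_\ell D_{n/\ell}-\langle\delta+s/2\rangle.
\]
If two points $x,x'$ of the cycle share a direction, then $\iota x,\iota x'$ share a different one. Thus $2(x|x')$ is the order of a cross-ratio of these four $K$-rational points, and so $(x|x')\geq1/2$.

The directions divide each block into classes of a common size $q$, where $q$ divides $N$ and $N/q\leq m$. Note that $\delta=0$ unless $q=N$.
\begin{itemize}
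\item If $q=1$, then $m\geq3$ and $s=0$, so $R_p\geq0$.
\item If $1<q<N$ and $m\geq3$, choose a prime $\ell\mid q$. Then $D_{n/\ell}\geq1$ and $D\geq(\ell-1)/(N-1)$. Hence $6D+w_\ell D_{n/\ell}\geq1$, and $R_p\geq0$.
\item If $1<q<N$ and $m\leq2$, then $q=N/2$. Hence $6D\geq3(N/2-1)/(N-1)>1$, and $R_p\geq0$.
\item If $q=N$, then $D\geq\langle\delta\rangle\geq1/2$, so $R_p\geq5\langle\delta\rangle-1>0$.
\end{itemize}

\subsection{Places of bad reduction}
Let $r\geq1$. We first express $R_p$ through integrals with respect to length on $\calH$. For $\eta\neq\xi$, let $k_X(\eta)$ be the number of points of the block $X$ beyond $\eta$. Put $\kappa_X=k_X/N$ and $\kappa=\langle\kappa_X\rangle$. Let $\Gamma_j(X)$ be the initial segment of $[\xi,v_j)$ of length $t_j(X)$. It is contained in $J\cup V$. By Lemma \ref{lem:tree}(1) and the definitions,
\[
U=\int_I\kappa,\qquad
E=\Big\langle\frac12\sum_j\int_{\Gamma_j(X)}\kappa_X\Big\rangle,\qquad
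D=\Big\langle\int_\calH\frac{k_X(k_X-1)}{N(N-1)}\Big\rangle.
\]

Let $\delta_j(X)$ be the least value of $(x|x')$ on $X\setminus\{v_j\}$. Choosing $x$ with $(x|v_j)=t_j$, and then $x'$ with $(x|x')=\delta_j$, gives $\beta_j\geq t_j-\delta_j$. The number $\delta_j$ is the length of the set of $\eta$ beyond which all of $X\setminus\{v_j\}$ lies. Since $v_1\neq v_2$, it follows that
\[
\frac{\delta_1+\delta_2}2\leq\int_\calH\varepsilon(k_X),
\]
where $\varepsilon(N)=1$, $\varepsilon(N-1)=1/2$, and $\varepsilon(k)=0$ otherwise. Accordingly we put
\[
\Phi_X=\frac{6k_X(k_X-1)}{N(N-1)}-\varepsilon(k_X),\qquad\Phi=\langle\Phi_X\rangle.
\]

\begin{lemma}\label{lem:num}
We have $\Phi_X\geq0$ and $1+3\Phi_X\geq\lambda\kappa_X$. Moreover, $\Phi_X$ is at least each of
\begin{equation}\label{eq:lines}
1.9\,\kappa_X-0.23,\qquad4.5\,\kappa_X-1,\qquad5.6\,\kappa_X-1.44,\qquad7.3\,\kappa_X-2.34.
\end{equation}
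\end{lemma}

\begin{proof}
Write $z=\kappa_X$. The first term of $\Phi_X$ is $Q=6z^2-6z(1-z)/(N-1)$, and $Q\geq6.5z^2-0.5z$. For $0\leq y\leq3/5$ we get
\[
\Phi_X-\big((13y-0.5)z-6.5y^2\big)\geq6.5(z-y)^2-\varepsilon(k_X)\geq0,
\]
because $6.5(1-\frac35)^2>1$ and $6.5(\frac{12}{13}-\frac35)^2>\frac12$. The values $y=\frac{12}{65},\frac5{13},\frac{61}{130},\frac35$ give \eqref{eq:lines}.

If $k_X\geq N-1$, then $\Phi_X\geq4$ and the first two assertions are clear. Otherwise $\Phi_X=Q\geq0$. The inequality of arithmetic and geometric means gives
\[
1+3Q\geq(2\sqrt{19.5}-1.5)z\geq7.3z.
\]
For $N\geq18$ we have $Q\geq(108z^2-6z)/17$, and in the same way
\[
1+3Q\geq(36/\sqrt{17}-18/17)z\geq7.67z.
\]
We conclude by \eqref{eq:lambda}.
\end{proof}

Suppose that some point of the cycle lies in the direction of $J$. By Lemma \ref{lem:tree}(4) we may write $I=[\xi,\xi']$. For $0<t<r/2$, let $\kappa_1(t)$ and $\kappa_2(t)$ be the values of $\kappa$ at the points of $I$ at distance $t$ and $r-t$ from $\xi$. Let $\kappa_3(t)$ be its value at the point of $J$ at distance $t$ from $\xi$. Since $\phi$ permutes the cycle, Lemma \ref{lem:tree}(2) and (3) show that for almost all $t$
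\begin{equation}\label{eq:kappa}
\kappa_3=\kappa_1-\kappa_2,\qquad\kappa_1+\kappa_3\leq1.
\end{equation}

\begin{lemma}\label{lem:bad}
At every place with $r\geq1$,
\[
R_p\geq\frac{5r}2-1+\int_I(\Phi-5.6\,\kappa)-1.9\int_J\kappa+\int_{\calH\setminus(I\cup J\cup A\cup V)}\Phi.
\]
\end{lemma}

\begin{proof}
We first claim that for all $k\not\equiv0\pmod n$
\begin{equation}\label{eq:gap}
D_k+\frac r2\geq\int_I\kappa+\int_J\kappa.
\end{equation}
A set of indices of density $\kappa$ meets its translate by $k$ in a set of density at least $2\kappa-1$. Thus $D_k\geq\int_I\max\{2\kappa-1,0\}$. If no point of the cycle lies in the direction of $J$, then \eqref{eq:gap} follows from $\max\{2\kappa-1,0\}+1/2\geq\kappa$. Otherwise \eqref{eq:kappa} shows that the right side of \eqref{eq:gap} is $\int_0^{r/2}2\kappa_1\,dt$, which is at most $r/2+D_k$. This proves the claim.

We now substitute \eqref{eq:gap}, the bound $s\leq2$, and the bound for $\beta_1+\beta_2$ into the definition of $R_p$. Since $\lambda-W-12=-5.6$, we obtain
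\[
R_p\geq\frac{5r}2-1-5.6\int_I\kappa+W\int_J\kappa
+\Big\langle\int_\calH\Phi_X+\frac12\sum_j\int_{\Gamma_j(X)}(1-\lambda\kappa_X)\Big\rangle.
\]
It remains to estimate the parts of the last term that lie on $J$ and on $A\cup V$.

By Lemma \ref{lem:num}, both $\Phi_X$ and $\Phi_X+1-\lambda\kappa_X$ are at least $-(\lambda-4.5)\kappa_X$. The part on $J$ is therefore at least $-(1.9+W)\int_J\kappa$.

The only other integrands that may be negative lie on $\Gamma_j(X)\cap V$. If such a set is nonempty, then $\xi$ is an endpoint of $I$. The line $A$ then lies in the direction of $I$, so it is disjoint from $J\cup V$. Let $\eta\in V$ be different from $\phi(\mu)$, and let $\eta^*\in A$ be its preimage. The point $\eta$ lies on only one of the rays $[\xi,v_j)$. A point $x$ lies beyond $\eta^*$ exactly when $\phi(x)$ lies beyond $\eta$. Hence the block preceding $X$ has $k_X(\eta)$ points beyond $\eta^*$.

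As $\phi$ doubles lengths on $A$, we get $\int_A\Phi=\frac12\int_V\Phi$. The part on $A\cup V$ is thus at least
\[
\Big\langle\frac12\sum_j\int_{\Gamma_j(X)\cap V}(3\Phi_X+1-\lambda\kappa_X)\Big\rangle,
\]
which is nonnegative by Lemma \ref{lem:num}.
\end{proof}

The bounds \eqref{eq:lines} are linear, so they also hold for the averages $\Phi$ and $\kappa$. In particular $\int_I(\Phi-5.6\,\kappa)\geq-1.44\,r$, and Lemma \ref{lem:bad} gives
\begin{equation}\label{eq:simple}
R_p\geq1.06\,r-1-1.9\int_J\kappa.
\end{equation}

\subsubsection{B1}
No point of the cycle lies in the direction of $J$. Then $\int_J\kappa=0$, and \eqref{eq:simple} gives $R_p\geq1.06\,r-1$.

\subsubsection{B2}
Here $r\geq2$ and some point of the cycle lies in the direction of $J$. By \eqref{eq:kappa} we have $\kappa_3\leq1/2$, so $\int_J\kappa\leq r/4$. Then \eqref{eq:simple} gives $R_p\geq0.585\,r-1$.

\subsubsection{B3}
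Here $r=1$ and some point $x$ of the cycle lies in the direction of $J$. The point $x$ projects to the endpoint $\xi$ of $I$, so $\iota x$ projects to $\xi'$. Both points are $K$-rational, hence $I\subset\calT$.

The midpoint $\mu$ is fixed by $\iota$, so it is a vertex of $\calT$ or the midpoint of an edge. In the second case $I$ would be an edge, and every $K$-rational point would project to one of its endpoints. By Lemma \ref{lem:tree}(3), no point of the cycle could then lie in the direction of $J$. Thus $\mu$ is a vertex, and $\xi$ and $\xi'$ are midpoints of edges.

It follows that every point of the cycle lies in the direction of $I$ or in that of $J$, and that $\kappa_1$ and $\kappa_2$ are constant. Write $\kappa_2=b$. Equality holds in the second part of \eqref{eq:kappa}, so
\[
\kappa_1=\frac{1+b}2,\qquad\kappa_3=\frac{1-b}2.
\]
Let $I'$ be the half of the edge through $\xi'$ that lies beyond $\xi'$. We have $\kappa=b$ on $I'$, and the interior of $I'$ does not meet $I\cup J\cup A\cup V$.

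We apply Lemma \ref{lem:bad}, using the last bound of \eqref{eq:lines} on $[\xi,\mu]$ and the first one on $[\mu,\xi']$ and on $I'$. These three segments and $J$ all have length $1/2$. We obtain
\[
2R_p\geq3+(1.7\,\kappa_1-2.34)+(-3.7\,b-0.23)+(1.9\,b-0.23)-1.9\,\kappa_3=0.1.
\]
This completes the proof of Proposition \ref{prop:local}.

\appendix
\section{Proof of Proposition \ref{prop:mw}}

Put $e_P=\min_{i\neq k}\ord_P(y_i-y_k)$ and $\calL=\mathcal O_C(-\sum_Pe_PP)$. We must bound $\deg\calL$. The functions $z_i=y_i-y_1$ are sections of $\calL$. Their values at a point are never all equal, and they are pairwise distinct outside $S$. If $S$ is empty then $\calL$ is trivial, so we assume that $S$ is nonempty. Let $C^\circ$ be the complement in $C$ of small open discs around the points of $S$.

\subsection{A flat circle bundle}
For $t\in C^\circ$ let
\[
\Sigma_t=(\calL_t\cup\{\infty\})\setminus\{z_1(t),\dots,z_N(t)\},
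\]
with base point $\infty$. These pointed surfaces form a smooth fiber bundle. Its structure group consists of the orientation-preserving diffeomorphisms of the sphere that fix $N+1$ points.

Since $N\geq3$, the universal cover of a model fiber is the unit disc. Let $o$ be a point above $\infty$. Each diffeomorphism in the structure group has a unique lift fixing $o$. This lift is quasiconformal, so it extends to the closed disc, and its boundary values depend only on the isotopy class of the diffeomorphism.

We thus obtain a bundle $\mathcal D$ of closed discs over $C^\circ$ with a section $o$, whose boundary $\partial\mathcal D$ is a flat circle bundle. The vertical tangent bundle along $o$ is $\calL^{-1}$. Both $\partial\mathcal D$ and the circle bundle of $\calL^{-1}$ are fiberwise homotopy equivalent to $\mathcal D\setminus o$.

\subsection{The boundary of the base}
Let $P\in S$, and trivialize $\calL$ near $P$. Choose a straight line in $\C$ that avoids the points $z_i(P)$ and has some of them on each side. We take the disc around $P$ so small that no $z_i(t)$ meets this line on its closure.

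For $t$ on the boundary of the disc, the line is a simple loop in $\Sigma_t$ based at $\infty$, and its class has infinite order. Traverse it infinitely often and lift the resulting path, starting from $o$. The lift never returns to $o$. It converges to a point of $\partial\mathcal D_t$, namely the attracting or parabolic fixed point of the corresponding deck transformation.

The loop does not depend on $t$, so these limit points form a flat section of $\partial\mathcal D$ over the boundary circle. The lifted paths give a homotopy in $\mathcal D\setminus o$ between this section and the initial direction of the loop. That direction is constant in our trivialization, so it extends over the disc around $P$. Hence the Euler number of $\partial\mathcal D$, relative to these flat sections, is $-\deg\calL$.

\subsection{The Milnor--Wood estimate}
Choose standard generators of $\pi_1(C^\circ)$, with the relation
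\[
\prod_{i=1}^\gamma[a_i,b_i]\prod_{P\in S}d_P=1.
\]
Lift their holonomies to homeomorphisms of $\R$ that commute with translation by $1$. For $d_P$ choose the lift that fixes the points above the flat section. The left side of the relation then lifts to translation by the relative Euler number, up to sign.

The translation number $\tau$ is invariant under conjugation and satisfies
\[
\tau(a^{-1})=-\tau(a),\qquad|\tau(ab)-\tau(a)-\tau(b)|\leq1
\]
(see \cite[\S2.3.3]{Cal}). We regard the lifted relation as a product of the $2\gamma+\#S$ factors $a_i$, $b_ia_i^{-1}b_i^{-1}$ and $d_P$. Their translation numbers add up to $0$. Therefore
\[
\deg\calL\leq2\gamma-1+\#S.
\]
This proves the proposition for $\gamma=0$. For $\gamma\geq1$, we apply the same bound on a connected unramified cover of $C$ of degree $d$, and get
\[
d\deg\calL\leq d(2\gamma-2+\#S)+1.
\]
Letting $d\to\infty$ finishes the proof. \qed

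\end{document}
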